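# Approximating the Value of Undiscounted Stochastic Games Is in UEOPL

Claude

*Autonomous unpublished manuscript*

**Abstract.** Zero-sum stochastic games with simultaneous moves are a basic model in game theory and verification. We study the complexity of approximating their undiscounted values. Good play can require doubly exponentially small probabilities, and the best previous upper bounds need an NP oracle. To remove the oracle, we first convexify the Bellman inequalities, which lets them tolerate relative errors in differences of values. We then round them to a monotone system whose unique solution has a short description. It follows that approximating mean-payoff, reachability and parity values lies in UEOPL, and hence in PPAD ∩ PLS. The corresponding gap problems lie in UP ∩ coUP.

## 1. Introduction

### 1.1. Setup

Let $\mathcal G$ be a zero-sum stochastic game on a set $S$ of $n$ states. At state $s$, the maximizer chooses $a\in[k]$ and the minimizer simultaneously chooses $b\in[k]$. The maximizer receives $r_{sab}\in[0,1]$, and play moves to $t$ with probability $P_{sabt}$. All data are rational and written in binary. Duplicating actions and rescaling rewards brings any finite game to this form.

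Give each state a weight $\beta_s\in(0,1]$ and the discount factor $1/(1+\beta_s)$. The discounted value $v^\beta\in[0,1]^S$ is the unique real solution of Shapley's equation [25]

$$
v_s=\operatorname{val}\left[\frac{\beta_s r_{sab}+\sum_{t\in S}P_{sabt}v_t}{1+\beta_s}\right]_{a,b},\qquad s\in S, \tag{1.1}
$$

where val denotes the value of a matrix game.

Undiscounted values are limits of discounted ones. Partition $S$ into classes $S_1,\dots,S_h$, put $\beta_s=\lambda_i$ on $S_i$, and define

$$
v^*=\lim_{\lambda_1\to0}\cdots\lim_{\lambda_h\to0}v^\beta . \tag{1.2}
$$

These limits exist because $v^\beta$ is bounded and semialgebraic. Two classical results interpret them.

- For $h=1$, the vector $v^*$ is the value of the **mean-payoff** game [6, 22]. Reachability and safety games are special cases.
- Let the classes be the priorities of a **parity** game, listed from most to least significant. Let the reward be 1 at even priorities and 0 at odd ones. Then $v^*$ is the value of the parity game [2, 15]; see also [3].

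### 1.2. Difference formulation

We consider the following search problem.

> **VALUE.** Given $\mathcal G$, the classes, and $\varepsilon=2^{-j}$ with $j$ in unary, find a rational vector $\hat v$ with $\|\hat v-v^*\|_\infty\le\varepsilon$.

It is convenient to write (1.1) in terms of differences. Add two terminals and set $V=S\cup\{\bot,\top\}$, $v_\bot=0$ and $v_\top=1$. For $d\in\mathbb R^V$, define the $k\times k$ matrix

$$
A^s(d)_{ab}=\sum_{t\in S}P_{sabt}d_t+\beta_s r_{sab}\,d_\top+\beta_s(1-r_{sab})\,d_\bot .
$$

Its coefficients are nonnegative and sum to $1+\beta_s\le2$. Equation (1.1) becomes

$$
\operatorname{val}A^s(v-v_s\mathbf 1)=0,\qquad s\in S. \tag{1.3}
$$

For $v^\beta$ to be close to $v^*$, the weights may have to be doubly exponentially small [17, 19]. The usual error estimate divides the residual of (1.3) by $\min_s\beta_s$. A certificate based on that estimate therefore needs exponentially many bits.

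### 1.3. Contributions

Our convexification is related to an observation of Li, Yu, Ying and Dhillon [21, Section 2.1]. The Bellman inequalities of a Markov decision process have a least solution. The linear objective can therefore be replaced by a quadratic one, or by another increasing convex function, and this supplies strictness that the original formulation lacks. They use the strictness to make a primal-dual flow converge. We apply an increasing convex function to the values inside the inequalities, and use the resulting slack to pay for rounding errors. The results are as follows.

- We prove that VALUE is in UEOPL, and so in PPAD ∩ PLS (Theorem 4.2). To our knowledge, even membership in TFNP was open, already for reachability. The approximation problem is thus not NP-hard unless NP = coNP.
- We prove the same for discounted games with weights $\beta_s=2^{-E_s}$, where the *exponents* $E_s$ are given in binary (Theorem 3.4).

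The proof has three steps. Convexification reduces the task to solving (1.3) with small relative errors in the differences $v_t-v_s$. Rounding these differences gives a monotone system with a unique, succinct solution. Finally, the matrix games inside that system are handled by smaller systems of the same kind.

### 1.4. Related work

When the discount factor is written in binary, approximating the value is in PPAD [12] and in UEOPL [5]. For undiscounted games, an exponential-time algorithm is given in [8]. The algorithms of [18, 23] run in polynomial time when the number of states is fixed. Exact comparison of the value with a threshold is at least as hard as the square-root-sum problem [11], which is one reason to study approximation.

The closest earlier work is that of Frederiksen and Miltersen [14], who placed reachability in TFNP[NP]. The same level of the polynomial hierarchy was later reached for mean payoff by Bose, Ibsen-Jensen and Totzke [7], and for parity and the limit (1.2) by Asadi, Chatterjee, Saona and Svoboda [3]. These are the best upper bounds we know of. The approach in these papers is to guess strategies in floating-point form and use an NP oracle to rule out good replies. We also use floating-point numbers, but for differences of values, and our certificate is checked one state at a time.

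Several recent advances concern neighboring problems. Turn-based stochastic mean-payoff games have a quasipolynomial algorithm [24], but there the players do not move simultaneously. Bounds for max-norm contractions that are polynomial in the number of bits of accuracy, such as the query bound of [9], become exponential here. Strongly polynomial linear programming (see [28]) counts arithmetic operations, whereas our matrix entries have exponentially many bits.

Some of our tools have known antecedents. Stability of values under relative perturbations goes back to Solan [26], and Theorem 2.1 is a local estimate of that kind. Our threshold systems are min-max functions in the sense of [16]. Their use for linear feasibility is related to [1, 10]. Grids whose fineness depends on the coordinate come from [13], and effective choices of discount factors appear in [3, 18].

### 1.5. Notations

Inequalities, absolute values and the positive part $A^+$ are taken entrywise. The $i$-th unit vector is $\mathbf e_i$. "Polynomial" always refers to the input length.

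A *sparse number* is a sum of polynomially many terms $c\,2^e$, with the rational $c$ and the integer $e$ written in binary. The sum or product of two sparse numbers can be formed in polynomial time.

Signs can also be found in polynomial time. Clear denominators, let $C$ be the sum of the absolute values of the coefficients, and sort the terms by decreasing exponent. If the first two terms $c2^e$ and $c'2^{e'}$ satisfy $|c|2^{e-e'}>C$, the sign is that of $c$. Otherwise merge them, obtaining a coefficient of absolute value at most $2C$, and repeat. Bisection then gives polynomially many bits of any quotient of sparse numbers that is bounded by $2^{\rm poly}$.

### 1.6. Contents

Section 2 introduces the convexified inequalities and the rounded system. Section 3 treats the matrix games and assembles the reduction. Section 4 passes to undiscounted values, and Section 5 discusses what remains open. The longer proofs are collected in Section 6.

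## 2. Convexified Bellman inequalities

### 2.1. Formulation

Suppose $v$ almost satisfies (1.3), and apply an increasing convex function $\phi$ to its entries. With the quadratic $\phi(y)=y+\alpha y^2$, a difference $d=v_t-v_s$ becomes $\phi'(v_s)d+\alpha d^2$. The factor $\phi'(v_s)$ is positive and common to the whole matrix at $s$, so it does not affect the sign of the value. The term $\alpha d^2$ is a gain for the maximizer.

This gain is too small to cover a relative error when $d$ is tiny. However, curvature is needed only at the $n$ points $v_s$. We concentrate it there by taking

$$
\phi(y)=y+2\eta\sum_{t\in S}|y-v_t| . \tag{2.1}
$$

The gain is now proportional to $|d|$ at every scale. This gives the following estimate, proved in Section 6.

**Theorem 2.1.** *Let $0\le\eta\le1/(4n)$ and $\theta\ge0$. Let $v\in[0,1]^V$ with $v_\bot=0$ and $v_\top=1$. Suppose that for every $s\in S$, with $d=v-v_s\mathbf 1$,*

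$$
\operatorname{val}A^s(d+\eta|d|)\ge-\theta,\qquad \operatorname{val}A^s(d-\eta|d|)\le\theta . \tag{2.2}
$$

*Then $|v_s-v_s^\beta|\le2n\eta+2\theta/\min_t\beta_t$ for all $s\in S$.*

Only the additive error $\theta$ is amplified by the discount. Polynomially many significant bits of each difference are therefore enough.

### 2.2. Threshold systems

A *threshold system* has integer variables $x_1,\dots,x_N\in\{0,\dots,W\}$ and two constants $x_\bot=0$, $x_\top=W$. It is specified by the following data.

- A finite set $\mathcal B$ of integers, called *breakpoints*, with $\min\mathcal B\le-W-1$. All breakpoints are congruent to 1 modulo some integer $U>N$. We write $\lfloor z\rfloor_{\mathcal B}$ for the largest breakpoint not exceeding $z$.
- For each variable $i$, a nondecreasing Boolean function $\psi_i$ of breakpoints indexed by the other variables and the two constants.

Set

$$
\Pi_i(x)=\psi_i\big((\lfloor x_t-x_i\rfloor_{\mathcal B})_{t\ne i}\big).
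$$

This predicate is nonincreasing in $x_i$ and nondecreasing in the other coordinates. The *direction* of variable $i$ at $x$ is

$$
\begin{cases}
\text{up}&\text{if }x_i<W\text{ and }\Pi_i(x+\mathbf e_i)=1,\\
\text{down}&\text{if }x_i>0\text{ and }\Pi_i(x)=0,\\
\text{zero}&\text{otherwise.}
\end{cases} \tag{2.3}
$$

The first two cases exclude each other. A *solution* is a point at which every direction is zero. The next lemma gives these systems the least-element property that underlies [21], together with uniqueness.

**Lemma 2.2.** *Choose a set of free variables and freeze the others at arbitrary values.*

*(a) There is exactly one point $x^\circ$ at which every free direction is zero.*

*(b) If no free direction at $x$ is up, then $x^\circ\le x$. If none is down, then $x^\circ\ge x$.*

*(c) Each free coordinate of $x^\circ$ is obtained from $0$, $W$ or a frozen coordinate by subtracting at most $N$ breakpoints.*

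*(d) Increasing the functions $\psi_i$ does not decrease $x^\circ$.*

### 2.3. The rounded game

From now until Section 4, let $\beta_s=2^{-E_s}$ with the integers $E_s\ge0$ given in binary. Let $U=2^u$ be the least power of two exceeding both $n$ and $k$. Set

$$
p=j+u+3,\qquad \eta=2^{-p},\qquad L=\max_sE_s+j+u+6,\qquad W=2^L .
$$

The integer $L$ has polynomially many bits, although $W$ need not. We use the floating-point breakpoints

$$
\mathcal B=\{1+Um2^e:\ m,e\in\mathbb Z,\ |m|\le2^{p+1},\ 0\le e\le L\}.
$$

For integers $|z|\le W+1$, the numbers $m2^e$ next to $y=(z-1)/U$ have spacing at most $\max(1,\eta|y|)$. Hence

$$
z-\eta|z|-2U\le\lfloor z\rfloor_{\mathcal B}\le z . \tag{2.4}
$$

There are at most $2^{\rm poly}$ breakpoints, and each is a sum of at most $p+2$ signed powers of two. One can convert between a breakpoint and its position in $\mathcal B$ in polynomial time. Thus $\lfloor z\rfloor_{\mathcal B}$ can be found by bisection when $z$ is sparse.

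For $d\in\mathcal B^{V\setminus\{s\}}$, put $d_s=0$ and $A=A^s(d)$. A *test* for state $s$ is a Boolean function $\psi_s(d)$ with three properties:

- **(T1)** $\psi_s$ is nondecreasing.
- **(T2)** If $\operatorname{val}A\ge0$, then $\psi_s(d)=1$.
- **(T3)** If $\psi_s(d)=1$, then $\operatorname{val}(A+\eta A^+)\ge-1$.

One test for each state defines a threshold system with variables $(x_s)_{s\in S}$. We call it the *outer system*.

**Theorem 2.3.** *For any choice of tests, the solution $x$ of the outer system satisfies $|x_s/W-v_s^\beta|\le\varepsilon/2$ for all $s\in S$.*

*Proof.* Fix $s$ and let $z=x-x_s\mathbf 1$. We claim that

$$
\operatorname{val}A^s(z+\eta|z|)\ge-1,\qquad \operatorname{val}A^s(z-\eta|z|)\le8U . \tag{2.5}
$$

The first inequality is clear if $x_s=0$, since then $z\ge0$. Otherwise $\Pi_s(x)=1$. The rounded differences $d$ satisfy $d\le z$, so $A^s(d)\le A^s(z)$ and $A^s(d)^+\le A^s(|z|)$. Now apply (T3).

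The second inequality is clear if $x_s=W$. Otherwise $\Pi_s(x+\mathbf e_s)=0$. By (T2), $\operatorname{val}A^s(d')<0$, where $d'_t=\lfloor z_t-1\rfloor_{\mathcal B}$ for $t\ne s$ and $d'_s=0$. By (2.4), $d'\ge z-\eta|z|-4U\mathbf 1$. The coefficients of each entry of $A^s$ sum to at most 2, which proves the claim.

Apply Theorem 2.1 to $x/W$ with $\theta=8U/W$. By the choice of $p$ and $L$, each of the two error terms is at most $\varepsilon/4$. ∎

## 3. Rescaled tests and the reduction

### 3.1. A monotone test for matrix games

The exact sign of $\operatorname{val}A$ would be a test. We cannot evaluate it directly, because the entries of $A$ can differ by doubly exponential factors. Instead, we let a second threshold system find the orders of magnitude of the maximizer's probabilities.

Fix a row $a$ and a positive vector $\rho\in\mathbb R^k$ with $\rho_a=1$. Define the *deficit* $\mu_a(A,\rho)$ as the least $\mu\in[0,1]$ for which some vector $\pi$ satisfies

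$$
0\le\pi\le\rho,\qquad \pi_a=1,\qquad \pi^{\mathsf T}A+\mu\,\rho^{\mathsf T}A^+\ge0 . \tag{3.1}
$$

If there is no such $\mu$, set the deficit to 1. The deficit is nonincreasing in $A$ and in $\rho$.

**Lemma 3.1.** *If the entries of $A$ and $\rho$ are sparse, then $\mu_a(A,\rho)$ can be approximated within $\delta$, deterministically, in time polynomial in the input length and $\log(1/\delta)$.*

For a state $s$ and a vector $d\in\mathcal B^{V\setminus\{s\}}$, we define an *inner system* $\Sigma(s,d)$. Its variables are $\xi_1,\dots,\xi_k\in\{0,\dots,W'\}$, where

$$
W'=U(2u+p+L+3).
$$

Note that $W'$ has polynomially many bits. The set $\mathcal B'$ of breakpoints consists of the integers in $[-W'-U,W'+U]$ that are congruent to 1 modulo $U$.

The function $\psi'_a$ of variable $a$ ignores the two constants. Given breakpoints $g=(g_{a'})_{a'\ne a}$, put

$$
\rho_a=1,\qquad \rho_{a'}=2^{2+(g_{a'}-1)/U}\quad(a'\ne a).
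$$

We want $\psi'_a$ to say that the deficit is small. Approximation errors could destroy monotonicity, so we let the threshold increase slightly with the arguments.

Let $\iota(d,g)$ be the sum of the positions of the entries of $d$ in $\mathcal B$ and of the entries of $g$ in $\mathcal B'$. Then $0\le\iota\le I$, where $I=(n+1)|\mathcal B|+k|\mathcal B'|\le2^{\rm poly}$. Put $\eta'=\eta/(12k)$, and let $\hat\mu$ be the approximation of $\mu_a(A^s(d),\rho)$ from Lemma 3.1 with error at most $\eta'/(2I)$. Define

$$
\psi'_a(d,g)=1\quad\Longleftrightarrow\quad \hat\mu\le\eta'\big(1+\iota(d,g)/I\big). \tag{3.2}
$$

If $(d,g)$ increases and is not unchanged, the right-hand side grows by at least $\eta'/I$, while $\hat\mu$ grows by at most $\eta'/I$. Thus $\psi'_a$ is nondecreasing in both $d$ and $g$. It is computable in polynomial time, and

$$
\mu_a=0\ \Longrightarrow\ \psi'_a=1\ \Longrightarrow\ \mu_a\le3\eta'<1 . \tag{3.3}
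$$

**Lemma 3.2.** *Let $\psi_s(d)=1$ exactly when the solution of $\Sigma(s,d)$ has a coordinate equal to $W'$. Then $\psi_s$ is a test.*

### 3.2. A discrete contraction

We recall the problem to which we reduce. An instance of One-Permutation Discrete Contraction (OPDC) [13] consists of a grid $\prod_{i=1}^M\{0,\dots,m_i\}$, with the $m_i$ in binary, and circuits that assign each coordinate a direction in $\{\text{up},\text{down},\text{zero}\}$ at each point.

An *$i$-slice* is obtained by freezing coordinates $i+1,\dots,M$. The instance is a *discrete contraction* if every $i$-slice has the following two properties.

- **(C1)** It contains exactly one point $y^\circ$ at which directions $1,\dots,i$ are zero.
- **(C2)** Let $y$ be a point of the slice at which directions $1,\dots,i-1$ are zero. Then direction $i$ at $y$ is up if $y_i<y_i^\circ$, and down if $y_i>y_i^\circ$.

The task is to find a point with all directions zero, or a witness that the instance is not a discrete contraction. Fearnley, Gordon, Mehta and Savani [13] prove that OPDC is in UEOPL and that UEOPL ⊆ PPAD ∩ PLS.

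The range $\{0,\dots,W\}$ is too large for such a grid, so we keep only integers with simple binary expansions. For an integer $x\ge0$, let $\nu(x)$ be the number of positions $e\ge0$ at which bits $e$ and $e+1$ of $x$ differ. Define

$$
G(K)=\{x\in\{0,\dots,W\}:\nu(x)\le K\},\qquad K\ge2 .
$$

**Lemma 3.3.** *(a) If two nonnegative integers $x,y$ differ by a sum of $m$ signed powers of two, then $\nu(x)\le\nu(y)+2m$.*

*(b) The set $G(K)$ has at most $(L+2)^K$ elements. Its size, and a sparse representation of its element of any given rank, are computable in time polynomial in $K$ and $\log L$.*

Number the states $1,\dots,n$ and set $K_s=2+2n(p+2)(n+1-s)$. The coordinates of our instance are, in order:

1. a block $\xi^{s,\sigma}\in\{0,\dots,W'\}^k$ for each $s\in S$ and $\sigma\in\{0,1\}$;
2. the outer variables $x_1,\dots,x_n$, where $x_s\in G(K_s)$ is represented by its rank.

The two blocks of state $s$ serve to evaluate the two predicates in (2.3). Algorithm 1 gives the directions.

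> **Algorithm 1. Directions at a grid point**
>
> 1. Convert the ranks to sparse integers $x_1,\dots,x_n$. Set $x_\bot=0$ and $x_\top=W$.
> 2. For each $s$ and $\sigma$, compute $d_t^{s,\sigma}=\lfloor x_t-x_s-\sigma\rfloor_{\mathcal B}$ for $t\in V\setminus\{s\}$.
> 3. Give the block $\xi^{s,\sigma}$ its directions in the system $\Sigma(s,d^{s,\sigma})$.
> 4. Set $\tau_{s,\sigma}=1$ if some coordinate of $\xi^{s,\sigma}$ equals $W'$, and $\tau_{s,\sigma}=0$ otherwise.
> 5. The direction of $x_s$ is up if $x_s<W$ and $\tau_{s,1}=1$. Failing that, it is down if $x_s>0$ and $\tau_{s,0}=0$. Otherwise it is zero.

**Theorem 3.4.** *This instance can be constructed in polynomial time and is a discrete contraction. From its unique solution one can compute, in polynomial time, a rational vector within $\varepsilon$ of $v^\beta$.*

## 4. Undiscounted games

It remains to choose the weights. Bounds of the following type are known [3, 18]. We prove the version we need in Section 6.

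**Lemma 4.1.** *Given an instance of VALUE, one can compute in polynomial time integers $E_s\ge0$, written in binary, such that $\beta_s=2^{-E_s}$ satisfies $\|v^\beta-v^*\|_\infty\le\varepsilon$.*

**Theorem 4.2.** *VALUE is in UEOPL, and hence in PPAD ∩ PLS. In particular, this holds for approximating the values of mean-payoff, reachability, safety and parity games with simultaneous moves.*

*Proof.* Apply Lemma 4.1 and Theorem 3.4, each with accuracy $\varepsilon/2$. The resulting OPDC instance is a discrete contraction, so its only valid answer is its solution. That solution gives a vector within $\varepsilon$ of $v^*$. ∎

**Corollary 4.3.** *Some language in UP ∩ coUP contains every tuple $(\mathcal G,s,c,\varepsilon)$ with $v_s^*\ge c+\varepsilon$ and no tuple with $v_s^*<c-\varepsilon$. VALUE is not NP-hard under polynomial-time Turing reductions unless NP = coNP.*

*Proof.* Let $\hat v$ be the vector produced from the unique solution, and take the language defined by $\hat v_s\ge c$. The solution is checked by Algorithm 1. It is the unique certificate of membership, and also the unique certificate of nonmembership. Bisection with this language as an oracle solves VALUE, and $\mathrm P^{\mathrm{NP}\cap\mathrm{coNP}}=\mathrm{NP}\cap\mathrm{coNP}$. ∎

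## 5. Conclusion and discussion

We have placed the approximation of undiscounted stochastic games in UEOPL, the class obtained for discounted games in [5]. Convexification makes the Bellman inequalities insensitive to relative errors. The least-element property then gives the rounded inequalities the structure of a discrete contraction.

The result is a complexity classification, and it does not give a polynomial-time algorithm. A natural next question is whether the outer system reduces to a max-norm contraction with only polynomially many bits of precision. Such a reduction would transfer algorithms for those contractions to undiscounted games.

## 6. Proofs

### 6.1. Proof of Theorem 2.1

Let $\phi$ be given by (2.1). For $s\in S$, put

$$
c_s=1+2\eta\sum_{t\in S}\operatorname{sign}(v_s-v_t)\in[\tfrac12,\tfrac32],
$$

with $\operatorname{sign}(0)=0$. For each $t\ne s$, convexity gives

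$$
|y-v_t|-|v_s-v_t|\ge\operatorname{sign}(v_s-v_t)(y-v_s).
$$

The term $t=s$ contributes $|y-v_s|$. Summing, and using $c_s\le2$, we obtain

$$
\phi(y)-\phi(v_s)\ge c_s(y-v_s)+2\eta|y-v_s|\ge c_s\big((y-v_s)+\eta|y-v_s|\big). \tag{6.1}
$$

Define $w_t=\phi(v_t)-2n\eta$ for $t\in V$. Since $0\le\phi(y)-y\le2n\eta$ on $[0,1]$,

$$
v_t-2n\eta\le w_t\le v_t . \tag{6.2}
$$

The map $d\mapsto\operatorname{val}A^s(d)$ is nondecreasing and positively homogeneous. Hence (6.1) and the first inequality of (2.2) give

$$
\operatorname{val}A^s(w-w_s\mathbf 1)\ge-2\theta,\qquad s\in S .
$$

Let $m=\max_{s\in S}(w_s-v_s^\beta)$, attained at $s$. For $t\in S$ we have $w_t-w_s\le v_t^\beta-v_s^\beta$. For a terminal $t$, (6.2) gives $w_t-w_s\le v_t^\beta-v_s^\beta-m$. In each entry of $A^s$, the terminal coefficients sum to $\beta_s$. By (1.3),

$$
-2\theta\le\operatorname{val}A^s(v^\beta-v_s^\beta\mathbf 1)-\beta_sm=-\beta_sm .
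$$

Together with (6.2), this shows that $v\le v^\beta+2n\eta+2\theta/\min_t\beta_t$ on $S$.

For the opposite bound, exchange the players and the terminals, and replace $r$ by $1-r$ and $v$ by $1-v$. The new game has value $1-v^\beta$, and the second inequality of (2.2) becomes the first. ∎

### 6.2. Proof of Lemma 2.2

Let $f_i(x)$ be the largest $y\in\{1,\dots,W\}$ for which $\Pi_i$ equals 1 after $x_i$ is replaced by $y$. If there is none, let $f_i(x)=0$. The map $f$ is nondecreasing, and direction $i$ is the sign of $f_i(x)-x_i$.

Restrict $f$ to the free coordinates. By Tarski's theorem [27], it has a least fixed point, which lies below every $x$ with $f(x)\le x$. It also has a greatest fixed point, which lies above every $x$ with $f(x)\ge x$. Thus (b) follows from (a).

For any point $x$, draw an arc from a variable $i$ to an index $t\ne i$ whenever $x_t-x_i\in\mathcal B$. This graph has no directed cycle. Indeed, a cycle of length $l\le N<U$ would give $l$ breakpoints with sum zero, whereas their sum is congruent to $l$ modulo $U$.

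(a) Suppose that the least fixed point $x$ and the greatest fixed point $x'$ differ. Let $J$ be the set of indices at which $x'-x$ attains its positive maximum. All indices in $J$ are free. Since the graph of $x$ is acyclic, some $i\in J$ has no arc into $J$.

For $t\notin J$, integrality gives $x'_t-x'_i\le x_t-x_i-1$. For $t\in J\setminus\{i\}$, the difference $x'_t-x'_i=x_t-x_i$ is not a breakpoint. In both cases,

$$
\lfloor x'_t-x'_i\rfloor_{\mathcal B}\le\lfloor x_t-x_i-1\rfloor_{\mathcal B}.
$$

Since $x'_i>0$, we have $\Pi_i(x')=1$, and therefore $\Pi_i(x+\mathbf e_i)=1$. Also $x_i<W$. So direction $i$ at $x$ is up, a contradiction.

(c) If $i$ is free and $0<x_i^\circ<W$, then $\Pi_i(x^\circ)=1$ and $\Pi_i(x^\circ+\mathbf e_i)=0$. Some rounded difference must change between these two points, so $i$ has an outgoing arc. Follow such arcs. After at most $N$ steps we reach a frozen variable or an index with value $0$ or $W$.

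(d) Increasing the $\psi_i$ increases $f$. At the old point $x^\circ$, no free direction of the new system is down. Now apply (b). ∎

### 6.3. Proof of Lemma 3.1

We may assume $\delta<1$. Put $\delta'=\delta/2$, substitute $\pi_i=\rho_iy_i$, and let $R_b=\sum_i\rho_iA^+_{ib}$. Then (3.1) reads

$$
y\in[0,1]^k,\qquad y_a=1,\qquad \sum_iy_i\rho_iA_{ib}+\mu R_b\ge0\quad\text{for all }b .
$$

Call row $i$ *blocked* if $\rho_iA_{ib}<-(2/\delta')R_b$ for some $b$. This is decided by exact comparisons of sparse numbers.

Consider a feasible pair with $\mu\le1$. In column $b$, the positive terms, including $\mu R_b$, total at most $2R_b$. Hence $y_i\le\delta'$ for every blocked row $i$. If row $a$ is blocked, there is no feasible pair, and we return 1.

Otherwise, set $y_i=0$ for all blocked rows. This lowers the sum in column $b$ by at most $\delta'R_b$, so it raises the deficit by at most $\delta'$.

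Columns with $R_b=0$ now impose no constraint. Divide every other column by $R_b$. The remaining coefficients lie in $[-2/\delta',1]$. Round them to within $\delta'/k$, which changes the least feasible $\mu\ge0$ by at most $\delta'$.

The result is a linear program of size polynomial in $k$ and $\log(1/\delta)$. Solve it exactly [20] and return the minimum of its value and 1. The total error is at most $2\delta'=\delta$. ∎

### 6.4. Proof of Lemma 3.2

The functions $\psi'_a$ are nondecreasing in $d$. By Lemma 2.2(d), so is the solution of $\Sigma(s,d)$. This proves (T1).

Let $\xi$ be that solution, write $A=A^s(d)$,and put $\omega_a=2^{\xi_a/U}$. If $g=\lfloor z\rfloor_{\mathcal B'}$, then $z/U-1\le(g-1)/U\le z/U$. The vector $\rho$ used by variable $a$ therefore satisfies

$$
\rho\le4\omega/\omega_a\ \text{ at }\xi,\qquad \rho\ge\omega/\omega_a\ \text{ at }\xi+\mathbf e_a . \tag{6.3}
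$$

For (T2), let $\pi$ be a probability vector with $\pi^{\mathsf T}A\ge0$. Choose $a$ to maximize $\pi_a/\omega_a$. Then $\pi_a>0$ and $\pi/\pi_a\le\omega/\omega_a$. By (6.3), the deficit of row $a$ at $\xi+\mathbf e_a$ is zero. By (3.3), its predicate there equals 1. Since its direction at $\xi$ is not up, $\xi_a=W'$.

For (T3), suppose $\max_a\xi_a=W'$. Every row $a$ with $\xi_a>0$ has predicate 1 at $\xi$. By (3.3) and (6.3), there is a vector $\pi^{(a)}\ge0$ with

$$
\pi^{(a)}_a=1,\qquad \omega_a(\pi^{(a)})^{\mathsf T}A\ge-12\eta'\,\omega^{\mathsf T}A^+ .
$$

Set $\pi=\sum_{a:\,\xi_a>0}\omega_a\pi^{(a)}$. If $\xi_a>0$, then $\pi_a\ge\omega_a$. If $\xi_a=0$, then $\omega_a=1$. Hence $\omega\le\pi+\mathbf 1$. Summing the inequalities and using $12k\eta'=\eta$ gives

$$
\pi^{\mathsf T}(A+\eta A^+)\ge-\eta\,\mathbf 1^{\mathsf T}A^+ .
$$

Every entry of $A$ has absolute value at most $U2^{p+L+3}$. Each entry on the right is therefore at least $-U^22^{p+L+3}=-2^{W'/U}$. On the other hand, $\|\pi\|_1\ge\max_a\omega_a=2^{W'/U}$. The mixed strategy $\pi/\|\pi\|_1$ proves (T3). ∎

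### 6.5. Proof of Lemma 3.3

(a) Adding or subtracting a power of two flips one contiguous block of bits, provided the result is nonnegative. This changes $\nu$ by at most 2. Perform the additions first, so that all intermediate results are nonnegative.

(b) An integer below $2^e$ is determined by the set of positions at which its bits alternate, and every subset of $\{0,\dots,e-1\}$ occurs. The number of such integers with $\nu\le K$ is thus

$$
C_K(e)=\sum_{i\le K}\binom ei\le(e+1)^K .
$$

Taking $e=L+1$ bounds the size of $G(K)$.

For $2^{e-1}\le x<2^e$, put $x'=2^e-1-x$. This is an order-reversing bijection onto $\{0,\dots,2^{e-1}-1\}$, and $\nu(x')=\nu(x)-1$. Counting ranks from zero, we obtain

$$
\operatorname{rank}_K(x)=C_K(e)-1-\operatorname{rank}_{K-1}(x').
$$

This recursion gives the rank of $W$, and so the size of $G(K)$. To invert it at a positive rank, find by bisection the least $e$ for which $C_K(e)$ exceeds that rank, and recurse on $x'$. After at most $K$ steps, $x$ is expressed as an alternating sum of numbers $2^e-1$. ∎

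### 6.6. Proof of Theorem 3.4

The instance has $2nk+n$ coordinates, each with polynomially many bits. By Lemmas 3.1 and 3.3, Algorithm 1 runs in polynomial time, so the circuits can be constructed in polynomial time. We verify (C1) and (C2).

First consider a slice whose last free coordinate is an inner variable. All outer variables are frozen, so the blocks are independent threshold systems. Lemma 2.2(a), applied to each block, gives (C1).

For (C2), suppose that direction $i$ at $y$ is not up. Then no free direction in its block is up, and Lemma 2.2(b) gives $y_i^\circ\le y_i$. Likewise, if direction $i$ is not down, then $y_i^\circ\ge y_i$. These are the contrapositives of the two assertions in (C2).

Now consider a slice whose last free coordinate is $x_s$. At any point where all inner directions are zero, each block is the unique solution of its inner system. At such a point,

$$
\tau_{t,\sigma}=\Pi_t(x+\sigma\mathbf e_t)
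$$

for every $t$ and $\sigma$, where $\Pi_t$ belongs to the outer system with the tests of Lemma 3.2. Algorithm 1 then returns exactly the directions of that system.

By Lemma 2.2(a), the outer system with $x_{s+1},\dots,x_n$ frozen has a unique integer point $x^\circ$ at which the free directions vanish. We must check that $x^\circ$ lies on the grid. Put $K_{n+1}=2$. The frozen coordinates, as well as $0$ and $W$, all have $\nu\le K_{s+1}$. By Lemmas 2.2(c) and 3.3(a),

$$
\nu(x_t^\circ)\le K_{s+1}+2n(p+2)=K_s\le K_t,\qquad t\le s .
$$

Hence $x^\circ$, together with its inner solutions, is the unique point required by (C1). Property (C2) follows from Lemma 2.2(b) as before, since ranks preserve order.

Finally, the outer coordinates of the solution of the full instance solve the outer system. Round each $x_s/W$ down to a multiple of $\varepsilon/2$. By Theorem 2.3, the result is within $\varepsilon$ of $v_s^\beta$. ∎

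### 6.7. Proof of Lemma 4.1

We use quantifier elimination in the following form [4, Theorem 14.16]. Consider an existential formula over the reals with $M$ quantified variables, $h$ free variables, and polynomials of degree at most 3 with $\tau$-bit integer coefficients. It is equivalent to a quantifier-free formula whose polynomials have degree $2^{O(M)}$ and integer coefficients of $\tau2^{O(Mh)}$ bits.

Fix $s\in S$ and $z\in\varepsilon\mathbb Z\cap[0,1]$. For $\lambda\in(0,1]^h$, the statement $v_s^\beta\ge z$ is expressed by such a formula of polynomial size. Quantify over $v$ and over a pair of mixed strategies at each state, and require those strategies to certify (1.3).

Consequently, there are integers $B,D\le2^{\rm poly}$, independent of $s$ and $z$, such that the statement is determined by the signs of integer polynomials in $\lambda$ of degree at most $D$. In each polynomial, the absolute values of the coefficients sum to at most $2^B$. The bounds $B$ and $D$ can be computed from the input length alone.

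Let

$$
\Omega=\{\lambda:\ 0<\lambda_1\le2^{-B-1},\quad 0<\lambda_{i+1}\le\lambda_i^{D+1}\ \text{ for }1\le i<h\}.
$$

We claim that each of these polynomials has constant sign on $\Omega$. For a nonzero polynomial, choose the monomial with the smallest exponent of $\lambda_h$. Break ties by the exponent of $\lambda_{h-1}$, and so on. On $\Omega$, the ratio of any other monomial to the chosen one is at most

$$
\frac{\lambda_i}{(\lambda_1\cdots\lambda_{i-1})^D}\le\lambda_1\le2^{-B-1},
$$

where $i$ is the largest index at which their exponents differ. The chosen coefficient is a nonzero integer, so it determines the sign.

Thus the truth of $v_s^\beta\ge z$ is constant on $\Omega$ for every $z$ under consideration. It follows that $v_s^\beta$ stays in a single interval of length $\varepsilon$ on $\Omega$. The iterated limit (1.2) can be taken within $\Omega$, so $v_s^*$ lies in the closure of that interval.

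For $s\in S_i$, take $E_s=(B+1)(D+1)^{i-1}$. The corresponding point $\lambda$ lies in $\Omega$. Since $i\le n$, these exponents have polynomially many bits. ∎

## References

[1] M. Akian, S. Gaubert, and A. Guterman, *Tropical polyhedra are equivalent to mean payoff games*, Internat. J. Algebra Comput., 22 (2012).

[2] L. de Alfaro, T. A. Henzinger, and R. Majumdar, *Discounting the future in systems theory*, ICALP, 2003.

[3] A. Asadi, K. Chatterjee, R. Saona, and J. Svoboda, *Concurrent stochastic games with stateful-discounted and parity objectives: Complexity and algorithms*, FSTTCS, 2024.

[4] S. Basu, R. Pollack, and M.-F. Roy, *Algorithms in Real Algebraic Geometry*, 2nd ed., Springer, 2006.

[5] E. Batziou, J. Fearnley, S. Gordon, R. Mehta, and R. Savani, *Monotone contractions*, STOC, 2025.

[6] T. Bewley and E. Kohlberg, *The asymptotic theory of stochastic games*, Math. Oper. Res., 1 (1976).

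[7] S. Bose, R. Ibsen-Jensen, and P. Totzke, *Bounded-memory strategies in partial-information games*, LICS, 2024.

[8] K. Chatterjee, R. Majumdar, and T. A. Henzinger, *Stochastic limit-average games are in EXPTIME*, Internat. J. Game Theory, 37 (2008).

[9] X. Chen, Y. Li, and M. Yannakakis, *Computing a fixed point of contraction maps in polynomial queries*, STOC, 2024.

[10] S. Chubanov, *A polynomial projection algorithm for linear feasibility problems*, Math. Program., 153 (2015).

[11] K. Etessami and M. Yannakakis, *Recursive concurrent stochastic games*, Log. Methods Comput. Sci., 4 (2008).

[12] K. Etessami and M. Yannakakis, *On the complexity of Nash equilibria and other fixed points*, SIAM J. Comput., 39 (2010).

[13] J. Fearnley, S. Gordon, R. Mehta, and R. Savani, *Unique end of potential line*, J. Comput. System Sci., 114 (2020).

[14] S. K. S. Frederiksen and P. B. Miltersen, *Approximating the value of a concurrent reachability game in the polynomial time hierarchy*, ISAAC, 2013.

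[15] H. Gimbert and W. Zielonka, *Discounting infinite games but how and why?*, Electron. Notes Theor. Comput. Sci., 119 (2005).

[16] J. Gunawardena, *Min-max functions*, Discrete Event Dyn. Syst., 4 (1994).

[17] K. A. Hansen, R. Ibsen-Jensen, and P. B. Miltersen, *The complexity of solving reachability games using value and strategy iteration*, Theory Comput. Syst., 55 (2014).

[18] K. A. Hansen, M. Koucký, N. Lauritzen, P. B. Miltersen, and E. P. Tsigaridas, *Exact algorithms for solving stochastic games*, STOC, 2011.

[19] K. A. Hansen, M. Koucký, and P. B. Miltersen, *Winning concurrent reachability games requires doubly-exponential patience*, LICS, 2009.

[20] L. G. Khachiyan, *A polynomial algorithm in linear programming*, Soviet Math. Dokl., 20 (1979).

[21] H. Li, H. Yu, L. Ying, and I. Dhillon, *Accelerating primal-dual methods for regularized Markov decision processes*, arXiv:2202.10506, 2022.

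[22] J.-F. Mertens and A. Neyman, *Stochastic games*, Internat. J. Game Theory, 10 (1981).

[23] M. Oliu-Barton, *New algorithms for solving zero-sum stochastic games*, Math. Oper. Res., 46 (2021).

[24] OpenAI, *Turn-based stochastic mean-payoff games in deterministic quasipolynomial time*, preprint, github.com/openai/math, 2026.

[25] L. S. Shapley, *Stochastic games*, Proc. Natl. Acad. Sci. USA, 39 (1953).

[26] E. Solan, *Continuity of the value of competitive Markov decision processes*, J. Theoret. Probab., 16 (2003).

[27] A. Tarski, *A lattice-theoretical fixpoint theorem and its applications*, Pacific J. Math., 5 (1955).

[28] *Strongly polynomial linear programming in $O(nm^2+m^{50})$ operations*, arXiv:2612.15390, 2026.
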